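\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\sd}{sd}

\begin{document}

\title{{\bf Cover times and Gaussian free fields:\\ an exact identity and the optimal error term}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every finite connected graph $G=(V,E)$, with Gaussian free field $\phi$,
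$$0\le \tcov-|E|\,(\E\max\phi)^2\le \tfrac12\,\thit\log(\tcov/\thit)+O(\thit).$$
The constant $\frac12$ is optimal. The error in the general estimates of Ding, Lee and Peres (2012) and of Zhai (2018) is $O(\sqrt{\thit\tcov})$, and logarithmic precision was known only on special graphs, such as the 2D lattices of Ding (2012). We also couple the random cover time with the squared maximum of the zero-average field, with an error of the same order. Both results come from an exact identity, in which the gap between the two quantities is a sum of squared spacings of record values. As an application, we show that the cover time of a thin 2D torus has Brownian excursion area fluctuations.
\end{abstract}

\section{Introduction}

This paper determines how accurately the Gaussian free field (GFF) predicts the cover time of a finite graph.

Let $G=(V,E)$ be a finite connected graph with at least two vertices. Let $(X_t)$ be the continuous-time random walk on $G$ with jump rate $1$, and let $\mu$ be its stationary law. Write $\tau_x=\inf\{t\ge0:X_t=x\}$ and
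$$\taucov=\max_{x\in V}\tau_x,\qquad \tcov=\max_{z}\E_z\taucov,\qquad \thit=\max_{z,x}\E_z\tau_x .$$
Let $\phi$ be the GFF on $G$ pinned at one vertex, normalized so that $\E(\phi_x-\phi_y)^2$ is the effective resistance between $x$ and $y$. Throughout, $C$ denotes an absolute constant whose value may change from line to line.

\begin{theorem}\label{thm-mean}
For every graph $G$ as above,
$$0\ \le\ \tcov-|E|\Big(\E\max_{x\in V}\phi_x\Big)^2\ \le\ \frac12\,\thit\log\frac{\tcov}{\thit}+C\,\thit .$$
\end{theorem}

The same precision holds for the whole distribution, provided the field is centered by its average. Define
\begin{equation}\label{eq-eta}
\eta_x=\sqrt{2|E|}\Big(\phi_x-\sum_{z}\mu(z)\phi_z\Big),\qquad M=\max_{x\in V}\eta_x .
\end{equation}
Then $M\ge0$ and $\frac12(\E M)^2=|E|(\E\max\phi)^2$. We write $\sd$ for standard deviation.

\begin{theorem}\label{thm-coupling}
For every $G$ and every initial law of the walk, there is a coupling of $\taucov$ and $M$ such that for all $p\ge1$,
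$$\big\|\taucov-\tfrac12M^2\big\|_p\le C\,p\,\thit\log\Big(2+\frac{\tcov}{p\,\thit}\Big).$$
In particular,
\begin{equation}\label{eq-sd}
\big|\sd(\taucov)-\E M\cdot\sd(M)\big|\le C\,\thit\log(2+\tcov/\thit).
\end{equation}
\end{theorem}

Behind these estimates is an exact formula. Start the walk from $\mu$, independently of $\eta$. Call a vertex $x$ a \emph{record} if $\eta_x>\eta_z$ for every $z$ with $\tau_z>\tau_x$. Let $Y_1>\dots>Y_k$ be the values of $\eta$ at the records, and put $Y_{k+1}=0$. Thus $Y_1=M$, the $Y_i$ are the successive maxima of $\eta$ over the shrinking uncovered set, and $Y_k$ is the value at the vertex covered last.

\begin{theorem}\label{thm-identity}
For every $G$,
$$\E_\mu\taucov=\frac12\,\E M^2+\frac12\,\E\sum_{i=1}^k(Y_i-Y_{i+1})^2 .$$
\end{theorem}

Ding, Lee and Peres \cite{DLP12} asked whether the standard deviation of $\taucov$ is always $O(\thit)$. On the square torus, such a bound corresponds to the tightness conjecture of Bramson and Zeitouni \cite{BZ09}. Estimate \eqref{eq-sd} reduces the question on any graph, up to the logarithm, to a question about a Gaussian maximum. We use this reduction to find a limit law which shows that the answer is negative even for 2D tori. Let $\mathbf b$ be a standard Brownian bridge on $[0,1]$, and set $\mathcal A=\max\mathbf b-\int_0^1\mathbf b(s)\,ds$. By Vervaat's transformation \cite{Ver79}, $\mathcal A$ is distributed as the area under a standard Brownian excursion.

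\begin{theorem}\label{thm-thin}
Let $G=\Z_\ell\times\Z_n$, where $n\to\infty$ and $K=\ell/n$ satisfies $(\log\log n)^2\ll K\ll(\log n)^2$. Then
$$\frac{\taucov-\E\taucov}{\sqrt{32/\pi}\;\ell^{3/2}n^{1/2}\log n}\ \Longrightarrow\ \mathcal A-\E\mathcal A,$$
and $\sd(\taucov)/\thit\to\infty$.
\end{theorem}

\noindent{\bf Remarks.}
(1) The proofs of Theorems~\ref{thm-mean}--\ref{thm-identity} apply to every finite irreducible reversible chain in continuous time. In that setting $\eta$ is defined as in Section~\ref{sec-prelim}, and $|E|(\E\max\phi)^2$ is read as $\frac12(\E M)^2$. Theorems~\ref{thm-mean} and \ref{thm-identity} also hold for the discrete-time walk, whose expected hitting and cover times are the same.

(2) The upper bound in Theorem~\ref{thm-mean} is attained up to $O(\thit)$. On the complete graph $K_n$ we have $\thit=n-1$ and $\tcov=n\log n+O(n)$. With i.i.d.\ standard Gaussians $g_i$,
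$$|E|(\E\max\phi)^2=\tfrac{n-1}{2}\big(\E\max_{i\le n}g_i\big)^2=n\log n-\tfrac12 n\log\log n+O(n).$$
Hence the constant $\frac12$ cannot be lowered, and Theorem~\ref{thm-coupling} is of optimal order for fixed $p$.

(3) On the torus $\Z_n^2$ we have $\thit=\frac2\pi n^2\log n+O(n^2)$ and $\E\max\phi=\sqrt{2/\pi}\,(\log n-\frac38\log\log n)+O(1)$, see \cite{BZ12,DRZ17}. The error term in our theorems is then $O(n^2\log n\log\log n)$, which is the precision reached by Ding \cite{Ding12}. Moreover, Theorem~\ref{thm-mean} gives
$$\tcov\le\tfrac2\pi n^2\log n\,\big(2\log n-\log\log n+O(1)\big),$$
and this is the true second-order term \cite{BK17,Abe21}. The coefficient of $\log\log n$ thus differs from that of the GFF by the same universal amount as on the complete graph.

(4) No regularity of the graph is needed. For example, consider any $n$-vertex planar graph of bounded degree whose effective resistances are $O(\log n)$. Its cover time is at least of order $n\log^2n$ by \cite{JS00}, so Theorem~\ref{thm-mean} gives $\sqrt{\tcov/|E|}=\E\max\phi+O(\log\log n)$.

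(5) Theorem~\ref{thm-mean} does not say where a particular graph lies inside the window. By Theorem~\ref{thm-identity} this is a question about the spacings of the records, and we do not pursue it. In particular, our results do not by themselves give tightness on the square torus.

\subsection{Related works}

Aldous \cite{Ald91} showed that $\taucov/\tcov\to1$ in probability when $\thit=o(\tcov)$. Ding, Lee and Peres \cite{DLP12} proved that $\tcov$ and $|E|(\E\max\phi)^2$ are comparable on all graphs, and that the first exceeds the second by at most $C\sqrt{\thit\tcov}$. The two quantities are asymptotically equal when $\thit=o(\tcov)$. This was proved by Ding \cite{Ding14} for trees and for graphs of bounded degree, and by Zhai \cite{Zhai18} in general.

Zhai's concentration bound has width $\sqrt{\thit\tcov}$, and to our knowledge it is the most precise earlier comparison valid on all graphs. His proof goes through a stochastic domination, which can be derived from Lupu's coupling \cite{Lupu16}, and this domination already yields the lower bound in Theorem~\ref{thm-mean} up to $O(\thit)$. What is new here is the upper bound, the coupling and the identity. Zhai's concentration bound follows in turn from Theorem~\ref{thm-coupling} and Gaussian concentration.

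On $\Z_n^2$ the leading term of the cover time was found in \cite{DPRZ04}. The general error $\sqrt{\thit\tcov}$ is of order $n^2\log^{3/2}n$ there, and Ding \cite{Ding12} reduced it to $n^2\log n\log\log n$ by an argument specific to the lattice. He pointed to the $\log\log$ discrepancy on binary trees \cite{DZ12} as an obstacle to going further with the GFF. The second-order term in two dimensions was later obtained in \cite{BK17,Abe21}, and tightness on the sphere in \cite{BRZ20}. Limit laws have recently been established by Louidor and Saglietti \cite{LS26} for wired planar domains, by Zhou \cite{Zhou26} for the discrete torus, and by Dembo, Rosen and Zeitouni \cite{DRZ26} for Brownian motion on the torus. The zero-average field already plays a central role in \cite{LS26}. Berestycki, Hermon and Teyssier \cite{BHT22} characterized the transitive graphs of bounded degree whose cover time has the standard Gumbel fluctuations. The tori in Theorem~\ref{thm-thin} lie outside that class.

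\subsection{A brief discussion}

The comparisons in \cite{DLP12,Ding12,Ding14,Zhai18} start from the generalized second Ray--Knight theorem \cite{EKMRS00}. It describes local times only after the square of an independent field has been added, and removing that square costs precision. We do not use this theorem. Instead we study the time needed to cover the level set $\{\eta\ge m\}$ of an independent field, as a function of $m$. For very negative $m$ this is $\taucov$, and for $m>M$ it is zero.

Raising $m$ by $dm$ lowers this time, on average, by $dm$ times the value of $\eta$ at the last visited vertex of the level set. The proof is an integration by parts, in the spirit of the random walk representation of \cite{BFS82}. It works because a walk started at $x$ covers a set in the same time whether or not $x$ belongs to the set.

The value of $\eta$ at that last vertex is $m$ plus an overshoot. Integrating $m$ gives $\frac12M^2$. The overshoot has mean at most about $\thit/m$, and integrating this from $\sqrt{\thit}$ to $\sqrt{\tcov}$ gives $\frac12\thit\log(\tcov/\thit)$. The overshoot bound plays a role similar to that of the detection estimate in \cite{Ding14}, but needs no assumption on degrees.

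\subsection{Preliminaries}\label{sec-prelim}

From now on we abbreviate $h=\thit$.

\smallskip
\noindent{\bf Dirichlet form and hitting times.}
Let $Q$ be the generator of the walk. For functions on $V$, set
$$\langle f,g\rangle=\sum_x\mu(x)f(x)g(x),\qquad \mu(f)=\langle f,1\rangle,\qquad \cE(f,g)=-\langle f,Qg\rangle .$$
By reversibility, $Q$ is self-adjoint. Let $H_x(z)=\E_z\tau_x$. Since $-QH_x=1$ off $x$ and $\mu(QH_x)=0$, we have
\begin{equation}\label{eq-H}
\cE(H_x,f)=\mu(f)-f(x)\qquad\text{for all }f.
\end{equation}
The Markov property gives $\P_z(\tau_x>2jh)\le2^{-j}$ for integers $j\ge0$, so $\|\tau_x\|_p\le Cph$ from any start. It also gives $\E_z\taucov\le h+\E_x\taucov$ for all $z,x$. Hence
\begin{equation}\label{eq-start}
\E_\mu\taucov\le\tcov\le\E_\mu\taucov+h .
\end{equation}
Note also that $\tcov\ge h$.

\smallskip
\noindent{\bf The zero-average field.}
The field $\eta$ in \eqref{eq-eta} has density proportional to $e^{-\cE(f,f)/2}$ on the hyperplane $\{f:\mu(f)=0\}$. For a general reversible chain we take this as the definition. Then $\cE(f,\eta)$ has variance $\cE(f,f)$, and \eqref{eq-H} gives $\eta_x=-\cE(H_x,\eta)$. Therefore
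\begin{equation}\label{eq-var}
0<\var\eta_x=\mu(H_x)\le h,\qquad \E(\eta_x-\eta_z)^2=H_x(z)+H_z(x).
\end{equation}
By Gaussian concentration (see \cite{AT07}),
\begin{equation}\label{eq-borell}
\var M\le h,\qquad \P\big(\pm(M-\E M)\ge r\big)\le e^{-r^2/2h}\quad(r\ge0).
\end{equation}
We write $N=\frac12\langle\eta,\eta\rangle$. By \eqref{eq-var} and Minkowski's inequality, $\|N\|_p\le Cph$.

Let $\nu$ be the image of $dm\times\P(d\eta)$, with $m\in\R$, under the linear bijection $(m,\eta)\mapsto\psi=m-\eta$ onto $\R^V$. Then
\begin{equation}\label{eq-nu}
\nu(d\psi)=\text{const}\cdot e^{-\cE(\psi,\psi)/2}\,d\psi,\qquad m=\mu(\psi),\qquad \tfrac12\langle\psi,\psi\rangle=\tfrac12m^2+N .
\end{equation}

\smallskip
\noindent{\bf Quantile couplings.}
For a real random variable $A$, let $q_A$ be its quantile function. Let $U$ be uniform on $(0,1)$ and set $\cW_p(A,A')=\|q_A(U)-q_{A'}(U)\|_p$. This is the minimum of $\|A-A'\|_p$ over all couplings, and it satisfies the triangle inequality. One coupling attains the minimum for all $p\ge1$ at once.

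\section{Covering the level sets of the field}\label{sec-identity}

In this section we connect $\taucov$ to $\frac12M^2$ by a one-parameter family of random variables, and we prove Theorem~\ref{thm-identity}. The walk starts from $\mu$ and is independent of $\eta$.

\subsection{An interpolation}

For $S\subseteq V$ let $\tau(S)=\max_{x\in S}\tau_x$, with $\tau(\emptyset)=0$. For $m\in\R$ define
$$S_m=\{x:\eta_x\ge m\},\qquad x_m=X_{\tau(S_m)},\qquad y_m=(\eta_{x_m}-m)\one\{m\le M\}.$$
If $m\le M$, then $x_m$ is the last visited vertex of $S_m$ and $y_m\ge0$ is its overshoot. If $m>M$, then $x_m=X_0$. Let $x_*=X_{\taucov}$, which is independent of $\eta$. Writing $m_\pm=\max(\pm m,0)$, set
$$B_m=\tau(S_m)+\tfrac12\min(m_+,M)^2+N,\qquad
v_m=\begin{cases}y_m,& m>0,\\ \eta_{x_m}\one\{|\eta_{x_*}|>|m|\},& m\le0.\end{cases}$$
We have $0\le B_m\le\taucov+\frac12M^2+N$, so by dominated convergence, in every $L^p$,
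\begin{equation}\label{eq-ends}
\lim_{m\to-\infty}B_m=\taucov+N,\qquad\lim_{m\to+\infty}B_m=\tfrac12M^2+N .
\end{equation}
Also $|v_m|\le\max_x|\eta_x|$. For each fixed level, both $m\mapsto B_m$ and $m\mapsto v_m$ are almost surely continuous at that level.

\begin{prop}\label{prop-flow}
For every $f\in C^1(\R)$ with bounded derivative and all $a<b$,
$$\E f(B_a)-\E f(B_b)=\int_a^b\E\big[v_m\,f'(B_m)\big]\,dm .$$
\end{prop}

The proof needs one consequence of reversibility. Fix $\lambda>0$ and let $u_S(z)=\E_ze^{-\lambda\tau(S)}$.

\begin{lemma}\label{lem-last}
For all $S\subseteq V$ and $\psi\in\R^V$,
$$\langle u_S,(\lambda-Q)\psi\rangle=\lambda\,\E_\mu\big[e^{-\lambda\tau(S)}\psi(X_{\tau(S)})\big].$$
\end{lemma}

\begin{proof}
If $S=\emptyset$, both sides equal $\lambda\mu(\psi)$. For nonempty $D\subseteq V$, put $\tau_D=\min_{x\in D}\tau_x$ and $P_D\psi(z)=\E_z[e^{-\lambda\tau_D}\psi(X_{\tau_D})]$. Then $P_D\psi=\psi$ on $D$, and $(\lambda-Q)P_D\psi=0$ off $D$. Using these facts for both $\psi$ and the constant $1$, together with self-adjointness, we get
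\begin{equation}\label{eq-PD}
\langle P_D1,(\lambda-Q)\psi\rangle=\langle(\lambda-Q)P_D1,P_D\psi\rangle=\langle1,(\lambda-Q)P_D\psi\rangle=\lambda\,\mu(P_D\psi).
\end{equation}
For nonempty $S$ and any function $F$ of time,
$$F(\tau(S))=\sum_{\emptyset\ne D\subseteq S}(-1)^{|D|+1}F(\tau_D).$$
Indeed, after grouping the sets $D$ by their first visited vertex $x$, the coefficient of $F(\tau_x)$ is $1$ if $x$ is the last visited vertex of $S$, and $0$ otherwise. Apply this with $F(t)=e^{-\lambda t}$ and with $F(t)=e^{-\lambda t}\psi(X_t)$, and sum \eqref{eq-PD} with the same signs.
\end{proof}

\begin{proof}[\emph{\textbf{Proof of Proposition~\ref{prop-flow}}}]
We first treat $f(w)=e^{-\lambda w}$. For $\psi\in\R^V$ let $S(\psi)=\{x:\psi_x\le0\}$, so that $S(m-\eta)=S_m$. Let
$$\rho(\psi)=\exp\big(-\tfrac12\langle\psi,(\lambda-Q)\psi\rangle\big),$$
and take $\chi\in C_c^\infty(\R)$. Since $u_{S\cup\{x\}}(x)=u_{S\setminus\{x\}}(x)$, the function $\psi\mapsto u_{S(\psi)}(x)$ does not depend on the coordinate $\psi_x$. Integrating first in that coordinate gives
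$$\int_{\R^V}u_{S(\psi)}(x)\,\frac{\partial}{\partial\psi_x}\big[\chi(\mu(\psi))\rho(\psi)\big]\,d\psi=0 .$$
The derivative equals $\mu(x)\big[\chi'(\mu(\psi))-\chi(\mu(\psi))\,((\lambda-Q)\psi)(x)\big]\rho(\psi)$. Summing over $x$, we obtain
$$\int\chi'(\mu(\psi))\,\mu(u_{S(\psi)})\,\rho(\psi)\,d\psi=\int\chi(\mu(\psi))\,\langle u_{S(\psi)},(\lambda-Q)\psi\rangle\,\rho(\psi)\,d\psi .$$
Put $W_m=\tau(S_m)+\frac12m^2+N$ and $F(m)=\E e^{-\lambda W_m}$. By Lemma~\ref{lem-last} and \eqref{eq-nu}, the last display reads
$$\int\chi'(m)F(m)\,dm=\lambda\int\chi(m)\,\E\big[(m-\eta_{x_m})e^{-\lambda W_m}\big]\,dm .$$
Both $F$ and the expectation on the right are continuous in $m$. Hence $F$ is $C^1$, and
\begin{equation}\label{eq-F}
F'(m)=\lambda\,\E\big[(\eta_{x_m}-m)e^{-\lambda W_m}\big].
\end{equation}
We claim that for $m\neq0$,
\begin{equation}\label{eq-laplace}
\frac{d}{dm}\E e^{-\lambda B_m}=\lambda\,\E\big[v_me^{-\lambda B_m}\big].
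\end{equation}

Suppose $m<0$. Then $B_m=W_m-\frac12m^2$, so by \eqref{eq-F} the left side of \eqref{eq-laplace} is $\lambda\E[\eta_{x_m}e^{-\lambda B_m}]$. On the event $\{|\eta_{x_*}|\le|m|\}$ we have $x_m=x_*$ and $B_m=\taucov+N$. This event and $N$ are unchanged under $\eta\mapsto-\eta$, so the event contributes zero to the expectation. This proves \eqref{eq-laplace} for $m<0$.

Suppose $m>0$. On $\{m\le M\}$ we have $W_m=B_m$. On $\{M<m\}$ we have $W_m=\frac12m^2+N$ and $x_m=X_0$. Since $\E[\eta_{X_0}\mid\eta]=0$, equation \eqref{eq-F} becomes
$$F'(m)=\lambda\,\E\big[y_me^{-\lambda B_m}\big]-\lambda m\,\E\big[e^{-\lambda(m^2/2+N)};\,M<m\big].$$
On the other hand,
\begin{align*}
F(m)-\E e^{-\lambda B_m}&=\E\big[e^{-\lambda(m^2/2+N)}-e^{-\lambda(M^2/2+N)};\,M<m\big]\\
&=-\lambda\int_0^m r\,\E\big[e^{-\lambda(r^2/2+N)};\,M<r\big]\,dr .
\end{align*}
Together these give \eqref{eq-laplace} for $m>0$.

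Integrating \eqref{eq-laplace} proves the proposition for $f(w)=e^{-\lambda w}$. For general $f$, the two sides of the proposition are the integrals of $f'$ against the finite signed measures
$$\big(\P(B_a>w)-\P(B_b>w)\big)\,dw\qquad\text{and}\qquad\int_a^b\E[v_m;\,B_m\in dw]\,dm$$
on $[0,\infty)$. We have just shown that these measures have the same Laplace transform, so they are equal.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-identity}}

Take $f(w)=w$ in Proposition~\ref{prop-flow}. For $m\le0$, the symmetry $\eta\mapsto-\eta$ used above and the equality $\E\eta_{x_*}=0$ give $\E v_m=\E[\eta_{x_m}-\eta_{x_*}]$. The variable in this expectation is nonnegative, because either $x_m=x_*$ or $\eta_{x_*}<m\le\eta_{x_m}$. Using \eqref{eq-ends} and Tonelli's theorem, we get
\begin{equation}\label{eq-mean}
\E_\mu\taucov-\tfrac12\E M^2=\int_\R\E v_m\,dm=\E\Big[\int_{-\infty}^0(\eta_{x_m}-\eta_{x_*})\,dm+\int_0^\infty y_m\,dm\Big].
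\end{equation}
For $m\le M$, the vertex $x_m$ is the last visited record with value at least $m$. Thus $\eta_{x_m}=Y_i$ when $Y_{i+1}<m\le Y_i$ and $i<k$, while $\eta_{x_m}=Y_k=\eta_{x_*}$ when $m\le Y_k$. It follows that
$$\int_{Y_k}^\infty y_m\,dm=\frac12\sum_{i<k}(Y_i-Y_{i+1})^2 .$$
The bracket in \eqref{eq-mean} exceeds this integral by $\int_0^{Y_k}(Y_k-m)\,dm$ if $Y_k\ge0$, and by $\int_{Y_k}^0(m-Y_k)\,dm$ if $Y_k<0$. In both cases the excess is $\frac12Y_k^2$, which is the term $i=k$ in the theorem. \qed

\section{Logarithmic error bounds}

In this section we estimate $v_m$ and prove Theorems~\ref{thm-mean} and \ref{thm-coupling}. The walk starts from $\mu$ unless we say otherwise.

\subsection{The overshoot}

The next lemma uses nothing about the order of the first visits except that it is independent of $\eta$.

\begin{lemma}\label{lem-overshoot}
For $0<a\le b$,
\begin{equation}\label{eq-over-mean}
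\int_a^b\E y_m\,dm\le h\log\frac ba+\frac{h^2}{b^2}.
\end{equation}
For every $m\in\R$ and $\delta>0$,
\begin{equation}\label{eq-over-tail}
\P(y_m\ge2\delta)\le2\exp\Big(-\frac{\delta m}{h}-\frac{\delta^2}{2h}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Condition on the walk, and use the variable $\psi=m-\eta$ from \eqref{eq-nu}. The sets
$$D_x=\{\psi:\ \psi_x\le0,\text{ and }\psi_z>0\text{ whenever }\tau_z>\tau_x\},\qquad x\in V,$$
are disjoint, and their union corresponds to $\{m\le M\}$. On $D_x$ we have $x_m=x$ and $y_m=-\psi_x$.

Fix $x$, and let $g=1-H_x/h$ and $\theta=\mu(g)$. Then $0\le g\le1$ and $g(x)=1$. By \eqref{eq-H},
$$\cE(g,\psi)=-\frac{m-\psi_x}{h},\qquad\cE(g,g)=\frac{1-\theta}{h}.$$
Suppose that $\psi\in D_x$ and $-\psi_x\ge\delta$. The translate $\psi'=\psi+\delta g$ again lies in $D_x$, and its level $m'=\mu(\psi')=m+\delta\theta$ lies in $[m,m+\delta]$. Moreover,
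\begin{align*}
\tfrac12\cE(\psi,\psi)-\tfrac12\cE(\psi',\psi')&=\frac\delta h\Big(m-\psi_x-\frac{\delta(1-\theta)}2\Big)\\
&\ge\frac\delta h\Big(m+\frac{\delta(1+\theta)}2\Big)\ \ge\ \frac\delta h\max\Big(m',\,m+\frac\delta2\Big).
\end{align*}
This bounds the density of $\nu$ at $\psi$ in terms of its density at $\psi'$. Now change variables from $\psi$ to $\psi'$ within each $D_x$, and sum over $x$. The sets $D_x$ are disjoint, and the image of $\nu$ under $\psi'\mapsto\mu(\psi')$ is Lebesgue measure. Hence, for all real $a\le b$,
\begin{equation}\label{eq-shift}
\int_a^b\P(y_m\ge\delta)\,dm\le\min\Big\{\int_a^{b+\delta}e^{-\delta m'/h}\,dm',\ \ (b-a+\delta)\,e^{-\delta(a+\delta/2)/h}\Big\}.
\end{equation}
The right side does not depend on the walk, so we may drop the conditioning.

For $a>0$, integrate the first bound in \eqref{eq-shift} over $\delta>0$. The range $m'\in[a,b]$ contributes $h\log(b/a)$. The range $m'\in[b,b+\delta]$ contributes at most $\int_0^\infty\delta e^{-\delta b/h}d\delta=h^2/b^2$. This proves \eqref{eq-over-mean}.

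If $y_m\ge2\delta$, then $x_r=x_m$ and $y_r\ge\delta$ for all $r\in[m,m+\delta]$. So $\delta\,\P(y_m\ge2\delta)\le\int_m^{m+\delta}\P(y_r\ge\delta)\,dr$, and the second bound in \eqref{eq-shift} gives \eqref{eq-over-tail}.
\end{proof}

\begin{lemma}\label{lem-speed}
Let $p\ge1$, $s=\sqrt{ph}$ and $b=\E M+s$. Then $\|v_m\|_p\le Cph/m$ for all $m>0$, and
$$\int_{-\infty}^s\|v_m\|_p\,dm+\int_b^\infty\|v_m\|_p\,dm\le Cph .$$
\end{lemma}

\begin{proof}
For $m>0$, the exponential tail in \eqref{eq-over-tail} gives the first assertion. For any $m$ and any $\delta\ge4m_-$, the right side of \eqref{eq-over-tail} is at most $2e^{-\delta^2/4h}$. Hence
$$\|y_m\|_{2p}\le C(m_-+s)\qquad\text{for all }m\in\R .$$
In particular the range $0<m\le s$ contributes at most $Cs^2$.

For $m\le0$ we have $|\eta_{x_m}|\le|m|+y_m$. Also $\P(|\eta_{x_*}|>|m|)\le2e^{-m^2/2h}$, by \eqref{eq-var} and the independence of $x_*$ and $\eta$. The Cauchy--Schwarz inequality gives
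$$\|v_m\|_p\le C(|m|+s)\,e^{-m^2/4s^2}.$$
For $m\ge b$ we have $0\le v_m\le(M-\E M)\one\{M\ge m\}$. By Cauchy--Schwarz and \eqref{eq-borell},
$$\|v_m\|_p\le Cs\,e^{-(m-\E M)^2/4s^2}.$$
Each of these two bounds integrates to at most $Cs^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-mean}}

Theorem~\ref{thm-identity} and \eqref{eq-start} give $\tcov\ge\frac12\E M^2\ge\frac12(\E M)^2$, which is the lower bound. In particular,
\begin{equation}\label{eq-EM}
\E M\le\sqrt{2\tcov}.
\end{equation}
For the upper bound we estimate the integral $\int_\R\E v_m\,dm$ in \eqref{eq-mean}. On $[\sqrt h,\ \E M+\sqrt h]$ we use \eqref{eq-over-mean}, and elsewhere we use Lemma~\ref{lem-speed} with $p=1$. This yields
$$\E_\mu\taucov\le\tfrac12\E M^2+h\log\Big(1+\frac{\E M}{\sqrt h}\Big)+Ch .$$
By \eqref{eq-EM} and $\tcov\ge h$, the logarithm is at most $\frac12\log(\tcov/h)+1$. Finally, $\E M^2\le(\E M)^2+h$ by \eqref{eq-borell}, and $\tcov\le\E_\mu\taucov+h$ by \eqref{eq-start}. \qed

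\subsection{Proof of Theorem~\ref{thm-coupling}}

Proposition~\ref{prop-flow} is a continuity equation for the law of $B_m$. We turn it into a coupling by following the quantiles. This is the one-dimensional case of a standard argument in optimal transport \cite[Chapter 8]{AGS05}.

Fix $\varepsilon>0$. Let $Z$ be an independent standard Gaussian, and let $\varphi_\varepsilon$ be the density of $\varepsilon Z$. Set $\Gamma(m,w)=\P(B_m+\varepsilon Z\le w)$. Proposition~\ref{prop-flow}, applied to $f(r)=\P(r+\varepsilon Z\le w)$, shows that $\Gamma$ is $C^1$, with
$$\partial_m\Gamma=\E\big[v_m\varphi_\varepsilon(w-B_m)\big],\qquad\partial_w\Gamma=\E\,\varphi_\varepsilon(w-B_m)>0 .$$
The ratio of these derivatives is $\bar v_m(w)=\E[v_m\mid B_m+\varepsilon Z=w]$. Let $q_m$ be the quantile function of $B_m+\varepsilon Z$. By the implicit function theorem,
$$\partial_mq_m(U)=-\bar v_m(q_m(U)).$$
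Since $q_m(U)$ has the law of $B_m+\varepsilon Z$, Jensen's inequality gives $\|\bar v_m(q_m(U))\|_p\le\|v_m\|_p$. Therefore, by Minkowski's inequality,
$$\cW_p(B_a+\varepsilon Z,\,B_b+\varepsilon Z)\le\int_a^b\|v_m\|_p\,dm .$$
Let $\varepsilon\to0$, $a\to-\infty$ and $b\to\infty$. Using \eqref{eq-ends}, Lemma~\ref{lem-speed} and \eqref{eq-EM}, we obtain
\begin{align*}
\cW_p\big(\taucov,\tfrac12M^2\big)&\le2\|N\|_p+\int_\R\|v_m\|_p\,dm\\
&\le Cph\Big(1+\log\Big(1+\frac{\E M}{\sqrt{ph}}\Big)\Big)\le Cph\log\Big(2+\frac{\tcov}{ph}\Big).
\end{align*}
This proves the first assertion for the stationary start.

Now let $T$ and $T'$ be the cover times from two initial laws. Run the first walk until it hits an independent vertex drawn from the second law, and then let it cover the graph afresh. This shows that $T$ is stochastically dominated by $T'+\xi$, for some $\xi\ge0$ with $\|\xi\|_p\le Cph$. Hence $(q_T-q_{T'})_+\le q_{T'+\xi}-q_{T'}$, and the right side has $L^p$ norm at most $\|\xi\|_p$. Exchanging $T$ and $T'$, we get $\cW_p(T,T')\le Cph$. The first assertion therefore holds for every initial law.

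Finally,
$$\tfrac12M^2=\tfrac12(\E M)^2+\E M\,(M-\E M)+\tfrac12(M-\E M)^2,$$
and by \eqref{eq-borell} the last term has $L^2$ norm at most $Ch$. Centering, we find that under the coupling
\begin{equation}\label{eq-linear}
\big\|\taucov-\E\taucov-\E M\,(M-\E M)\big\|_2\le Ch\log(2+\tcov/h).
\end{equation}
This implies \eqref{eq-sd}. \qed

\section{Random walk on thin 2D tori}

In this section we prove Theorem~\ref{thm-thin}. In view of \eqref{eq-linear}, the task is to find the fluctuations of $M$, and we will see that they come from the long direction of the torus. Set
$$u=\sqrt{8\ell n/\pi}\,\log n,\qquad \gamma=\sqrt{\ell n}\,\log\log n .$$
The assumptions on $K$ say exactly that $\gamma\ll\ell\ll u$.

\subsection{The maximum of the field}

The eigenvalues of $-Q$ are $\sin^2(\pi j/\ell)+\sin^2(\pi j'/n)$ for $(j,j')\in\Z_\ell\times\Z_n$. Write $\eta=\xi+\zeta$, where $\xi$ collects the Fourier modes with $j'=0$. The fields $\xi$ and $\zeta$ are independent and translation invariant in law, and $\xi$ depends only on the first coordinate.

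For functions $f$ of that coordinate, $\cE(f,f)=(4\ell)^{-1}\sum_i(f(i+1)-f(i))^2$. So we may realize $\xi$ as
$$\xi(i)=2\ell\Big(\mathbf b(i/\ell)-\frac1\ell\sum_{j=0}^{\ell-1}\mathbf b(j/\ell)\Big).$$
In particular $\var\xi(i)\le C\ell^2$, and $\max\xi/(2\ell)\to\mathcal A$ in $L^1$.

\begin{lemma}\label{lem-thin}
We have $\E|M-\max\xi-u|\le C\gamma$ and $h\le C\ell n(\log n+K)$.
\end{lemma}

\begin{proof}
For $s>0$, comparing the sum with an integral gives
$$\sum_{j\in\Z_\ell}\frac1{\sin^2(\pi j/\ell)+s^2}\le\frac1{s^2}+\frac\ell\pi\int_{-\pi/2}^{\pi/2}\frac{d\theta}{\sin^2\theta+s^2}\le\frac1{s^2}+\frac\ell s .$$
Summing over $s=\sin(\pi j'/n)$ for $1\le j'<n$, we get
$$\var\zeta_x\le\sigma^2:=\tfrac2\pi\ell n\log n+C\ell n .$$
By \eqref{eq-var}, $h\le4\max_x\var\eta_x$, which proves the bound on $h$.

Let $\Delta=M-\max\xi-u$ and $w=\sigma\sqrt{2\log(\ell n)}$. Since $\log(\ell n)=2\log n+O(\log\log n)$, we have $w\le u+C\gamma$. A union bound gives
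$$\E(\max\zeta-w)_+\le\ell n\int_w^\infty e^{-r^2/2\sigma^2}dr\le\frac{\sigma^2}{w}\le C\gamma .$$
As $M\le\max\xi+\max\zeta$, it follows that $\E\Delta_+\le C\gamma$.

It remains to show that $\E\Delta\ge-C\gamma$. Let $D$ be a square box of side $\lfloor n/2\rfloor$, and let $\phi^D$ be the GFF on $D$ with zero boundary values. Bramson and Zeitouni \cite{BZ12} proved that, in our normalization,
$$\E\max\phi^D=\sqrt{2/\pi}\,\big(\log n-\tfrac38\log\log n\big)+O(1).$$
Identifying all vertices outside the interior of $D$ can only decrease effective resistances. So the Sudakov--Fernique inequality (see \cite{AT07}) and $2|E|=4\ell n$ give
$$\E\max_D\eta\ge\sqrt{4\ell n}\ \E\max\phi^D\ge u-C\gamma .$$
Let $\omega$ be the maximum of $|\xi(i)-\xi(i')|$ over pairs at distance at most $n$ in $\Z_\ell$. The Brownian modulus of continuity gives $\E\omega\le C\sqrt{\ell n\log(2K)}\le C\gamma$. Since $\xi$ is centered,
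$$\E\max_D\zeta\ge\E\max_D\eta-\E\omega\ge u-C\gamma .$$
Now choose, as a function of $\xi$, a translate $D'$ of $D$ that contains a maximizer of $\xi$. Then $M\ge\max\xi-\omega+\max_{D'}\zeta$. By independence and translation invariance, $\E\max_{D'}\zeta=\E\max_D\zeta$. Hence $\E\Delta\ge-C\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-thin}}

Since $\gamma\ll\ell\ll u$, Lemma~\ref{lem-thin} shows that
$$\E M\sim u,\qquad\frac{M-\E M}{2\ell}\Longrightarrow\mathcal A-\E\mathcal A .$$
Let $h_0=C\ell n(\log n+K)$ be the bound on $h$ from that lemma, and note that $h_0\le Cu^2$. Theorem~\ref{thm-mean} and the inequality $h\log(\tcov/h)\le\tcov$ give $\tcov\le Cu^2$. The function $r\mapsto r\log(2+t/r)$ is increasing, so the right side of \eqref{eq-linear} is at most $Ch_0\log(2+Cu^2/h_0)$.

We compare this error with $u\ell$, which has order $\ell n\sqrt K\log n$. If $K\le\log n$, their ratio is $O(\log\log n/\sqrt K)$. If $K>\log n$, it is $O(z\log(1/z))$ with $z=\sqrt K/\log n$. In both cases the ratio tends to $0$. Therefore
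$$\frac{\taucov-\E\taucov}{2u\ell}\Longrightarrow\mathcal A-\E\mathcal A,$$
and $2u\ell=\sqrt{32/\pi}\,\ell^{3/2}n^{1/2}\log n$. Since $\mathcal A$ is not constant, Fatou's lemma gives $\liminf\sd(\taucov)/(u\ell)>0$. We have also shown that $h\le h_0=o(u\ell)$, so $\sd(\taucov)/\thit\to\infty$. \qed

\end{document}
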